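\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wed}{\wedge}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\title[Sharp forms of the subsolution theorem]{Sharp forms of the subsolution theorem for the complex Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Dirichlet problem for the complex Monge-Amp\`ere equation in a strictly pseudoconvex domain of $\bC^n$, $n\ge2$. If there is a subsolution of class $C^{0,\alpha}$, we prove that the solution is of class $C^{0,\alpha/n}$, and that this exponent is optimal. We also show that a continuous subsolution need not give a continuous solution, which answers a question of Ko\l odziej in the negative. The modulus of continuity $(\log\log\frac1r)^{-p}$ for the subsolution guarantees a continuous solution exactly when $p>1$.
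\end{abstract}

\maketitle

\section{Introduction}

The weak theory of the complex Monge-Amp\`ere equation goes back to Bedford and Taylor \cite{BT76,BT82}. One of its central results is Ko\l odziej's theorem \cite{Ko95} that the Dirichlet problem has a bounded solution whenever it has a bounded subsolution. This paper is about how much regularity passes from the subsolution to the solution.

Throughout, $\Omega\subset\bC^n$, $n\geq 2$, is a bounded strictly pseudoconvex domain. For $\vphi\in PSH(\Omega)\cap C^0(\bar\Omega)$ vanishing on $\partial\Omega$, let $\cM(\vphi,\Omega)$ be the set of positive Borel measures $\mu\le(dd^c\vphi)^n$. For every such $\mu$ the problem
\begin{equation}\label{DP}
u\in PSH\cap L^\infty(\Omega),\qquad (dd^cu)^n=\mu,\qquad \lim_{z\to\partial\Omega}u(z)=0
\end{equation}
has a unique solution, and $\vphi\le u\le0$.

Zeriahi \cite[Question 17]{DGZ16} asked whether $u$ is H\"older continuous when $\vphi\in C^{0,\alpha}(\bar\Omega)$. N.-C. Nguyen proved this in \cite{Ng18} for $\vphi$ of finite Monge-Amp\`ere mass. In \cite{Ng20} he removed that assumption and allowed H\"older boundary data. The exponent given by the proof in \cite{Ng20} is smaller than $\alpha(\alpha/3)^n$. Extensions to Hessian equations, with explicit exponents, are in \cite{BZ20,KN24}. These results leave two questions, the second of which is due to Ko\l odziej \cite[Question 14]{DGZ16}.

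\begin{prob}
What is the best H\"older exponent of $u$ when $\vphi\in C^{0,\alpha}(\bar\Omega)$? Is $u$ continuous when $\vphi$ is merely continuous?
\end{prob}

We answer both.

\begin{thm}\label{thm:main}
Let $0<\alpha\le1$, $\vphi\in C^{0,\alpha}(\bar\Omega)$ and $\mu\in\cM(\vphi,\Omega)$. Then the solution of \eqref{DP} satisfies
\[
|u(z)-u(z')|\le C|z-z'|^{\alpha/n},\qquad z,z'\in\bar\Omega,
\]
where $C$ depends only on $\Omega$, $\alpha$ and $\|\vphi\|_{C^{0,\alpha}}$. For every $\Omega$ and $\alpha$, no exponent larger than $\alpha/n$ is valid, even for $\vphi$ of finite Monge-Amp\`ere mass.
\end{thm}

\begin{thm}\label{thm:cont}
Let $\varpi$ denote the modulus of continuity of $\vphi$.
\begin{enumerate}
\item[(a)] If $\int_0^{1/2}\frac{\varpi(r)}{r|\log r|}\,dr<\infty$, then the solution of \eqref{DP} is continuous for every $\mu\in\cM(\vphi,\Omega)$.
\item[(b)] In the unit ball $\bB\subset\bC^n$ there are $\vphi$ with $\varpi(r)=O(1/\log\log\frac1r)$ and an absolutely continuous, compactly supported $\mu\in\cM(\vphi,\bB)$ for which the solution of \eqref{DP} is discontinuous.
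\end{enumerate}
\end{thm}

Ko\l odziej and Nguyen \cite{KN20} proved (a) with $\varpi^{1/n}$ in place of $\varpi$. For $\varpi=(\log\log\frac1r)^{-p}$ their condition is $p>n$, while Theorem~\ref{thm:cont} shows that the right one is $p>1$. We do not claim that the condition in (a) is necessary for every modulus. A different sufficient condition, based on symmetries, was recently given in \cite{HDLH26}, where Ko\l odziej's question is recorded as open.

There is a parallel with $L^p$ densities on compact K\"ahler manifolds. There Hu and Zhou \cite{HZ26} obtained all exponents below $2(p-1)/(np)$ by a flow method; they report that McCleerey announced the same estimate, and that the endpoint is open. Our method is different, and it reaches the endpoint in Theorem~\ref{thm:main} by a localisation. At the scale where the H\"older quotient of $u$ is largest, the Ohsawa--Takegoshi theorem gives a peak function whose superlevel sets have controlled volume, and we iterate on these sets.

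Several ingredients are borrowed. Mollifying $\vphi$ and integrating by parts one factor at a time comes from \cite{DNS10,Ng18}, and the iteration on level sets from \cite{Ko98}. The use of peak functions is modelled on Demailly's approximation \cite{De92}. Kiselman's transform was applied to H\"older estimates in \cite{DDGKPZ14}. The example for the exponent $\alpha/n$ is in the spirit of those in \cite{Pl05,GKZ08}.

\section{A general H\"older estimate}

Write $\beta=dd^c|z|^2$ and $\Omega_r=\{z\in\Omega:\operatorname{dist}(z,\partial\Omega)>r\}$, and let $|E|$ be the Lebesgue measure of $E$. Fix a smooth radial probability density $\chi$, nonincreasing in $|z|$ and positive exactly on the open unit ball. Put $v_r(z)=\int v(z+rx)\chi(x)\,dV(x)$. For plurisubharmonic (psh) $v$, the function $v_r$ is nondecreasing and convex in $\log r$, and
\begin{equation}\label{slope}
r\,\partial_rv_r\le\tfrac12r^2\Delta v_r .
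\end{equation}
Indeed, $\partial_rv_r=r\int(\Delta v)(z+rx)\tilde\chi(x)\,dV(x)$, where $\tilde\chi(x)=\int_{|x|}^1s\chi(s)\,ds\le\frac12\chi(x)$.

We use the comparison and domination principles and the Chern--Levine--Nirenberg inequality \cite{BT82}, together with the following results.
\begin{enumerate}
\item[(K)] \cite{Ko98} In a fixed ball of $\bC^m$, for $0\le f\in L^2$ with $\|f\|_{L^2}\le1$, there is a continuous psh function $p$ with $(dd^cp)^m=f\,dV$ and $|p|\le C$.
\item[(H)] \cite[Theorem 4.4.2]{Ho90} If $W$ is subharmonic on an open subset of $\bC$ and $\int|g|^2e^{-W}<\infty$, then $\bar\partial y=g$ has a solution with $\int|y|^2e^{-W}(1+|\zeta|^2)^{-2}\le\int|g|^2e^{-W}$.
\item[(OT)] \cite{OT87} Let $W\in PSH(\Omega)$ and let $\ell$ be a complex line. A holomorphic function $f$ on $\Omega\cap\ell$ has a holomorphic extension $F$ with $\int_\Omega|F|^2e^{-W}\le C_\Omega\int_{\Omega\cap\ell}|f|^2e^{-W}$, if the right side is finite.
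\item[(M)] \cite{Ki78} For $v\in PSH(\Omega)\cap C^0(\bar\Omega)$ and $0<\delta<R$, the function $\min_{\delta\le r\le R}(v_r-\log r)$ is psh in $\Omega_R$. This is the minimum principle applied to the psh function $(z,\tau)\mapsto v_{|e^\tau|}(z)-\operatorname{Re}\tau$.
\end{enumerate}

The estimate in Theorem~\ref{thm:main} will be deduced from the next statement.

\begin{thm}\label{thm:general}
Let $\vphi\in PSH(\Omega)\cap C^{0,\alpha}(\bar\Omega)$, $0<\gamma\le\alpha/n$ and $\gamma<\gamma'\le1$. Let $u\in PSH(\Omega)$ be H\"older continuous on $\bar\Omega$ with some exponent. Suppose that $(dd^cu)^n\le(dd^c\vphi)^n$ and
\[
|u(z)-u(\xi)|\le B|z-\xi|^{\gamma'},\qquad z\in\bar\Omega,\ \xi\in\partial\Omega .
\]
Then $|u(z)-u(z')|\le C|z-z'|^\gamma$ on $\bar\Omega$, where $C$ depends only on $\Omega,\alpha,\gamma,\gamma',B$ and $\|\vphi\|_{C^{0,\alpha}}$.
\end{thm}

We begin with a form of integration by parts that is used in both sections.

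\begin{lem}\label{lem:parts}
Let $v$ and $X+v$ be locally bounded psh functions on an open set $D$, with $\{X\ge0\}\Subset D$. Let $T=dd^cp_1\wed\dots\wed dd^cp_{n-1}$ with $p_i$ locally bounded and psh, and let $\eta$ be a difference of continuous psh functions. Then
\[
\Big|\int X_+\,dd^c\eta\wed T\Big|\le2\sup_{\{X\ge0\}}|\eta|\int_{\{X\ge0\}}dd^cv\wed T .
\]
\end{lem}

\begin{proof}
The function $X_+=\max\{X+v,v\}-v$ has compact support. So the signed measure $dd^cX_+\wed T$ has total mass zero, and the integral on the left equals $\int\eta\,dd^cX_+\wed T$. This measure is at least $-dd^cv\wed T$, and it vanishes on $\{X<0\}$ by plurifine locality \cite{BT87}. Hence its total variation is at most $2\int_{\{X\ge0\}}dd^cv\wed T$.
\end{proof}

We now set up the proof of Theorem~\ref{thm:general}. Extend $\vphi$ to a bounded $\alpha$-H\"older function on $\bC^n$. Assume that $u$ is not constant, and choose $0<\gamma_0\le\gamma/2$ with $u\in C^{0,2\gamma_0}(\bar\Omega)$. Constants may depend on $\gamma_0$. This does no harm: once we know that $u\in C^{0,\gamma}$, we can repeat the proof with $\gamma_0=\gamma/2$.

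For $\sigma>0$ let
\[
M=\max_{z\ne z'}\frac{|u(z)-u(z')|}{|z-z'|^\gamma+\sigma|z-z'|^{\gamma_0}} .
\]
It is enough to bound $M$ independently of $\sigma$, so we suppose that $M$ is very large and seek a contradiction. Take a pair of points where the maximum is attained. Let $\delta$ be their distance and $h$ the absolute difference of the values of $u$. Then $h\ge M\delta^\gamma$, so $\delta\to0$ as $M\to\infty$. The function $v=u/h$ satisfies
\begin{equation}\label{norm}
|v(z)-v(z')|\le\max\{(|z-z'|/\delta)^{\gamma_0},\,(|z-z'|/\delta)^{\gamma}\}.
\end{equation}
Put
\[
\theta=\delta^\alpha h^{-n}\le M^{-n},\qquad R=\delta^{\gamma/\gamma'},\qquad L=\log(R/\delta).
\]
Thus $L$ is a fixed positive multiple of $\log(1/\delta)$. By \eqref{norm},
\begin{equation}\label{upper}
0\le v_r-v\le r/\delta,\qquad \Delta v_r\le C\delta^{-2}\qquad\text{on }\Omega_R,\quad \delta\le r\le R .
\end{equation}
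The boundary hypothesis gives
\begin{equation}\label{bdry}
|v(z)-v(z')|\le10B/M\quad\text{if $z,z'$ are within $5R$ of one boundary point.}
\end{equation}
In particular the extremal pair lies in $\Omega_{4R}$.

\begin{lem}\label{lem:peak}
There are constants $\Lambda,A\geq1$ and $0<c_1\le1$, a point $z_0\in\Omega_{4R}$ and a holomorphic function $F$ on $\Omega$ such that
\begin{equation}\label{z0}
v_r(z_0)-v(z_0)\ge c_1\log\frac r{\Lambda\delta},\qquad \Lambda\delta\le r\le R,
\end{equation}
and such that $G=\log|F|^2-A(v-v(z_0))$ satisfies
\[
G(z_0)=0,\qquad \int_\Omega e^G\,dV\le C\delta^2,\qquad G\le CL\ \text{ on }\overline{\Omega_R}.
\]
\end{lem}

\begin{proof}
Let $z,z'$ be the extremal pair, so that $|v(z)-v(z')|=1$. Let $H\geq v$ be the harmonic function in $B(z,\Lambda\delta/4)$ with boundary values $v$. By \eqref{norm} and the gradient estimate, $|H(z)-H(z')|\le C\Lambda^{\gamma-1}\le\frac12$ for a suitable constant $\Lambda$. Hence $H-v\ge\frac12$ at one of the two points, which we call $z_0$. We may assume $v(z_0)=0$.

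The harmonic majorant of $v$ in the larger ball $B(z_0,\Lambda\delta/2)$ dominates $H$. So the mean of $v$ on the sphere of radius $\Lambda\delta/2$ about $z_0$ is at least $\frac12$. Spherical means are averages of circular means, so the same holds for the circular mean in some complex line $\ell$ through $z_0$. Both means are convex in $\log r$, and they are at most $\frac14$ for $r=4^{-1/\gamma_0}\delta$. Their slopes with respect to $\log r$ are therefore at least some $c>0$ for $r\geq\Lambda\delta/2$. For a suitable $c_1$ this gives \eqref{z0}, and it shows that the Riesz measure of $v|_\ell$ has mass at least $c_1$ in the disc of radius $\Lambda\delta$ about $z_0$.

Take a coordinate $\zeta$ on $\ell$ in which this disc is the unit disc. Let $\nu$ be the Riesz measure restricted to it, and put $p(\zeta)=\int\log|\zeta-\xi|\,d\nu(\xi)$. We have $|v|\le C$ for $|\zeta|\le5$. Jensen's formula on discs of radius $3$ then gives $|p|\le C$ for $|\zeta|\le2$. For $|\zeta|\geq2$ we have $p\ge c_1\log(|\zeta|-1)$. With $A=6/c_1$ it follows that
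\[
e^{-Ap}\le C(1+|\zeta|^2)^{-3}.
\]
The function $v-p$ is subharmonic on $\Omega\cap\ell$ and uniformly bounded on the unit disc. Let $\vartheta$ be a cut-off function supported in that disc and equal to $1$ near $0$. Solve $\bar\partial y=\bar\partial\vartheta$ by (H), with $W=A(v-p)+\log|\zeta|^2$. Then $f=\vartheta-y$ is holomorphic, $f(0)=1$, and
\[
\int|f|^2e^{-Av}\le C\int|f|^2e^{-A(v-p)}(1+|\zeta|^2)^{-3}\le C
\]
in the coordinate $\zeta$. In the Euclidean area of $\ell$ the bound is $C\delta^2$, and (OT) provides $F$. Finally, \eqref{norm} and the mean value inequality on balls of radius $\delta$ give $e^G\le C\delta^{2-2n}$ on $\overline{\Omega_R}$.
\end{proof}

Next let $X$ be any continuous function on $\overline{\Omega_R}$ with $\max X=0$. Put
\[
E_s=\{X>s\},\qquad a(s)=\int_{E_s}(dd^cv)^n,\qquad b(s)=\delta^{-2}|E_s| .
\]

\begin{defn}
Let $\lambda\ge1$. A level $s\in[-\lambda,0)$ is \emph{$\lambda$-admissible} if $X+\lambda v$ is psh in $\Omega_R$, $E_s\subset\Omega_{2R}$, and there is $r$ with $\delta\le r\le\min\{\lambda\delta,R\}$ such that
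\begin{equation}\label{lower}
\Delta v_r\ge\lambda^{-1}\delta^{-2}\quad\text{on }E_s .
\end{equation}
\end{defn}

All negative levels above an admissible one are admissible. In the next two statements $s$ is $\lambda$-admissible, $0<k\le1$ and $\Theta=\lambda/k$. The constants do not depend on $X,s,k,\lambda$.

\begin{lem}\label{lem:mixed}
Let $C_0\geq1$ and let $p_1,\dots,p_n$ be continuous psh functions in $\Omega_R$. Suppose that for each $i$ either $|p_i|\le C_0\lambda$ or $|p_i-v|\le C_0\lambda$. Then
\[
\int_{\{X\ge s+k\}}dd^cp_1\wed\dots\wed dd^cp_n\le C\Theta^{2n}a(s),\qquad C=(8nC_0)^n.
\]
\end{lem}

\begin{proof}
Let $q_i$ be $p_i-C_0\lambda$ or $p_i-v-C_0\lambda$, so that $-2C_0\lambda\le q_i\le0$. Set
\[
w=v+\frac{X-s}{2\lambda}+\tau\sum_i q_i,\qquad \tau=\frac k{8nC_0\lambda^2}.
\]
Then $dd^cw\ge\tau\sum dd^cp_i$. Moreover $w\le v$ on $\partial E_s$, and $w>v$ on $\{X\ge s+k\}$. The comparison principle in $E_s$ gives $\int_{E_s\cap\{w>v\}}(dd^cw)^n\le a(s)$, and the claim follows.
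\end{proof}

The following two inequalities are the core of the argument.

\begin{prop}\label{prop:two}
There is $N\geq 1$, depending only on $n,\alpha,\gamma_0$, such that for all $K\ge1$
\begin{align}
a(s+2k)&\le C\theta\,\big[K^{-1}a(s)+(K\Theta)^Nb(s)\big],\label{mass}\\
b(s+2k)&\le C\Theta^N\,b(s)^{1/2}a(s).\label{vol}
\end{align}
\end{prop}

\begin{proof}
We first prove \eqref{mass}. Put $Y=(X-s-k)_+\le\lambda$ and $I=\Theta^{2n+1}a(s)$. For $Q\ge1$ let $\psi$ be the mollification of $\vphi$ at scale $\delta Q^{-1/\alpha}$. On $\Omega_R$,
\[
|\vphi-\psi|\le C\delta^\alpha Q^{-1},\qquad 0\le dd^c\psi\le C\delta^{\alpha-2}Q^{2/\alpha}\beta .
\]
We have
\[
(dd^c\vphi)^n-(dd^c\psi)^n=dd^c(\vphi-\psi)\wed\sum_{j=0}^{n-1}(dd^c\vphi)^j\wed(dd^c\psi)^{n-1-j}.
\]
Lemma~\ref{lem:parts}, applied to $X-s-k$ and $\lambda v$, and Lemma~\ref{lem:mixed} yield
\begin{equation}\label{first}
\int Y(dd^c\vphi)^n\le\int Y(dd^c\psi)^n+C\delta^\alpha Q^{-1}I .
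\end{equation}
Diagonalising $dd^c\psi$ at a point and using \eqref{lower}, we find that on $E_s$
\begin{equation}\label{point}
(dd^c\psi)^n\le C\lambda\delta^\alpha Q^{2/\alpha}\,dd^cv_r\wed(dd^c\psi)^{n-1}.
\end{equation}

For $0\le m\le n-1$ put $J_m=\int Y\,dd^cv_r\wed(dd^c\psi)^m\wed\beta^{n-1-m}$. By \eqref{upper}, $J_0\le C\lambda b(s)$. The function $\psi$ is uniformly $\alpha$-H\"older on $\bC^n$. So for $S\ge1$ its mollification $\psi'$ at scale $S^{-1/\alpha}$ satisfies $|\psi-\psi'|\le C/S$ and $dd^c\psi'\le CS^{2/\alpha}\beta$. Replace one factor $dd^c\psi$ in $J_m$ by $dd^c\psi'+dd^c(\psi-\psi')$. Since $|v_r-v|\le\lambda$, the same two lemmas give
\[
J_m\le CS^{2/\alpha}J_{m-1}+CS^{-1}I .
\]
By induction on $m$ there are exponents $e_m$ with
\[
J_m\le C(S^{e_m}J_0+S^{-1}I)\qquad\text{for all }S\ge1;
\]
in the inductive step one uses the bound for $J_{m-1}$ with $S^{1+2/\alpha}$ in place of $S$. Take $m=n-1$ and $S=\lambda Q^{1+2/\alpha}$. Together with \eqref{first} and \eqref{point} this gives, for some $N'$,
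\[
k\,h^na(s+2k)\le\int Y(dd^c\vphi)^n\le C\delta^\alpha\big[Q^{-1}I+(\lambda Q)^{N'}b(s)\big].
\]
The choice $Q=K\Theta^{2n+2}$ proves \eqref{mass}.

For \eqref{vol} we may assume that $E_{s+2k}\ne\emptyset$. Let $P_i\subset\bC^{n-1}$ be its image under the projection that forgets $z_i$. For $z\in E_{s+2k}$ consider the disc centred at $z$ in the $z_i$-direction, of radius $\delta\Theta^{-1/\gamma_0}$. On this disc $\lambda|v-v(z)|\le k$. Since $X+\lambda v$ is psh, the mean of $X$ over the disc exceeds $s+k$. As $X-s\le\lambda\mathbf 1_{E_s}$, the set $E_s$ fills at least the fraction $\Theta^{-1}$ of the disc. By Fubini's theorem,
\[
|P_i|\le\Theta^{1+2/\gamma_0}\,b(s).
\]
By (K), in a fixed large ball of $\bC^{n-1}$ there is a uniformly bounded continuous psh function $p_i$ with $(dd^cp_i)^{n-1}=|P_i|^{-1/2}\mathbf 1_{P_i}dV$. Regard it as a function independent of $z_i$. Lemma~\ref{lem:mixed} gives
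\[
|P_i|^{-1/2}\int_{E_{s+2k}}\frac{\partial^2v_r}{\partial z_i\partial\bar z_i}\,dV
\le C\int_{E_{s+2k}}dd^cv_r\wed(dd^cp_i)^{n-1}\le C\Theta^{2n}a(s).
\]
Insert the bound for $|P_i|$, sum over $i$ and use \eqref{lower}.
\end{proof}

\begin{cor}\label{cor:lower}
If the level $-2$ is $\lambda$-admissible, then $a(-2)+b(-2)\ge c\lambda^{-8N^2}$.
\end{cor}

\begin{proof}
Put $y=a+b$. Suppose $-2\le s<s+4k\le-1$ and $y(s)\le1$. Apply \eqref{vol} at the level $s$, and then \eqref{mass} at the level $s+2k$ with $K=y(s)^{-1/(4N)}$. Since $\theta\le1$,
\[
y(s+4k)\le C(\lambda/k)^{2N}y(s)^{1+1/(4N)} .
\]
Let $s_j=-1-2^{-j}$. If $y(s_0)\le c\lambda^{-8N^2}$ with $c$ small, induction gives $y(s_j)\le2^{-8N^2j}y(s_0)$. Then $|E_{-1}|=0$, which is impossible because $E_{-1}$ is open and nonempty.
\end{proof}

It remains to construct a function $X$ that violates this lower bound.

\begin{proof}[End of the proof of Theorem~\ref{thm:general}]
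On $\overline{\Omega_R}$ define
\[
t=1+\frac1{c_1}+\max_{\delta\le r\le R}\Big\{\log\frac r\delta-\frac{v_r-v}{c_1}\Big\}.
\]
This function is continuous, $t\ge1$ by \eqref{norm}, and $t(z_0)\le C$ by \eqref{z0}. By (M), $v/c_1-t$ is psh. We claim that for $1\le S\le L$ and $r=\delta e^S$,
\begin{equation}\label{claim}
\{t\le S\}\subset\Omega_{2R},\qquad \Delta v_r\ge c\,e^{-3S}\delta^{-2}\ \text{ on }\{t\le S\}.
\end{equation}
Indeed, $v_r-v\ge c_1$ on this set, so the inclusion follows from \eqref{bdry}. For $r'=(c_1/2)^{1/\gamma_0}\delta$ we have $v_{r'}-v\le c_1/2$. Convexity in $\log r$ and \eqref{slope} then give $c_1/2\le v_r-v_{r'}\le CSr^2\Delta v_r$.

Let $P\geq2$ be a large constant, to be fixed below; $M$ is taken large in terms of $P$. Constants that depend on $P$ are written $C_P,c_P$. Let $z_*$ be a maximum point of $G-Pt-\log t$ on $\overline{\Omega_R}$, and put $T=t(z_*)$. Comparison with $z_0$ shows that
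\[
G(z_*)\ge PT-C_P .
\]
Since $G\le CL$, we get $T\le L/4$ once $P$ and $L$ are large. Define
\[
X=\max\Big\{-L,\ T\big(G-G(z_*)\big)-(PT+1)(t-T)\Big\}.
\]
Then $X$ is continuous, $X(z_*)=0$, and $X+C_PTv$ is psh. By the choice of $z_*$, the second entry of the maximum is at most $-T\,\Gamma(t/T)$, where
\[
\Gamma(x)=x-1-\log x\ge\max\{0,\ x/2-1,\ 1/2-x\}.
\]
Hence $\max X=0$. Moreover, for $1\le j\le J:=\lfloor L/4\rfloor$ we have on $E_{-j}$
\[
T/2-j\le t\le2T+2j\le L,
\]
\[
G\ge Pt-j-C_P\ge PT/2-(P+1)j-C_P .
\]
By \eqref{claim} and Lemma~\ref{lem:peak}, the level $-j$ is $\lambda_j$-admissible, and
\[
\lambda_j=C_Pe^{6(T+j)},\qquad b(-j)\le C_Pe^{-PT/2+(P+1)j}.
\]

Now use \eqref{mass} with $k=\frac12$ and $K=Ce^{\kappa}$, where $\kappa\ge6N+P+2$ is a large constant depending on $P$. This gives
\[
a(-j+1)\le e^{-\kappa}a(-j)+C_P\,\theta\,e^{(6N-P/2)T}e^{(6N+P+1)j}.
\]
The Chern--Levine--Nirenberg inequality on balls of radius $R/2$ gives $a(-J)\le Ch^{-n}R^{-2n}\le e^{CL}$. So we can choose $\kappa$ such that $e^{-\kappa(J-3)}a(-J)\le C_Pe^{-PL}$. Iterating from $j=J$ down to $j=4$ and summing the geometric series, we obtain
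\[
a(-3)\le C_P(\theta+e^{-L})\,e^{(6N-P/2)T}.
\]
Since $b(-3)\le C_P$, inequality \eqref{vol} gives $b(-2)\le C_Pe^{6NT}a(-3)$. By Corollary~\ref{cor:lower},
\[
c_P\,e^{-48N^2T}\le a(-2)+b(-2)\le C_P(\theta+e^{-L})\,e^{(12N-P/2)T}.
\]
Fix $P\ge96N^2+24N$, also large enough for the bound $T\le L/4$ above. Then $\theta+e^{-L}\ge c_P$. But $\theta$ and $e^{-L}$ tend to $0$ as $M\to\infty$. Thus $M$ is bounded independently of $\sigma$, and we let $\sigma\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \cite[Theorem B]{Ng20}, $u$ is H\"older continuous on $\bar\Omega$ with some exponent. Since $\vphi\le u\le0$, Theorem~\ref{thm:general} applies with $\gamma=\alpha/n$ and $\gamma'=\alpha$.

We turn to optimality. Assume $0\in\Omega$, let $\rho\in C^2(\bar\Omega)$ be a psh defining function, and write $z=(z_1,z')$. For $b>2(n-1)$ put
\[
\tau=\frac{2(n-1)}b,\qquad a=\frac\alpha{1-\tau},\qquad S=|z_1|^a+|z'|^b,\qquad w=S^{1/n}.
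\]
Since $\log S$ is psh, so is $w$. Where $z_1\neq0$ and $z'\neq 0$ we have
\[
dd^cw\le S^{1/n-1}dd^cS,\qquad (dd^cS)^n=C|z_1|^{a-2}|z'|^{(b-2)(n-1)}dV,
\]
and $S^{n-1}\ge|z_1|^{a\tau}|z'|^{(b-2)(n-1)}$. The remaining set is pluripolar and carries no mass. Therefore
\[
(dd^cw)^n\le C|z_1|^{\alpha-2}dV\le(dd^cg)^n,\qquad g=C'(|z_1|^\alpha+|z'|^2).
\]
Fix a ball $U\Subset\Omega$ about $0$ and $0<\eps<1$ with $\{w\le\eps\}\subset U$. Take $c>1+\sup_\Omega(w+g)$, and then $A$ with $A\rho<-c$ on $U$. Set
\[
u=\max\{w-c,A\rho\},\qquad
\vphi=\max\{w-c,\eps-c,A\rho\}+\max\{g-c,A\rho\}.
\]
Both functions are multiples of $\rho$ near $\partial\Omega$, so they vanish there and have finite mass. As $\max\{w,\eps\}$ is a Lipschitz function of $S$, we have $\vphi\in C^{0,\alpha}(\bar\Omega)$. The first summand of $\vphi$ equals $u$ on $\{w>\eps\}$. On $U$ the second summand equals $g-c$, while $u=w-c$. Hence $(dd^cu)^n\le(dd^c\vphi)^n$. Finally, $u(z_1,0)-u(0)=|z_1|^{a/n}$ for small $z_1$, and $a\to\alpha$ as $b\to\infty$.
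\end{proof}

Nonzero boundary data can be treated in the same way.

\begin{cor}
Let $\vphi,\mu$ be as in Theorem~\ref{thm:main}, and let $\psi\in C^{0,2\kappa}(\partial\Omega)$ with $0<\kappa\le\frac12$. The solution of $(dd^cu)^n=\mu$ with boundary values $\psi$ belongs to $C^{0,\gamma}(\bar\Omega)$ whenever $\gamma\le\alpha/n$ and $\gamma<\kappa$.
\end{cor}

\begin{proof}
The solution $H$ of the homogeneous equation with boundary values $\psi$ lies in $C^{0,\kappa}(\bar\Omega)$ by \cite[Theorem 6.2]{BT76}, and $H+\vphi\le u\le H$. Apply \cite[Theorem B]{Ng20} and Theorem~\ref{thm:general} with $\gamma'=\min\{\alpha,\kappa\}$.
\end{proof}

\section{Continuous subsolutions}

In this section we prove Theorem~\ref{thm:cont}. The letters introduced for the proof of Theorem~\ref{thm:general} are now free. We need the estimate
\begin{equation}\label{volcap}
|E|\le C\exp\big(-c_0\operatorname{cap}(E,\Omega)^{-1/n}\big)
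\end{equation}
for the Bedford--Taylor capacity of open sets $E\Subset\Omega$; see \cite{Ko05} or \cite{Ng18}.

\begin{proof}[Proof of Theorem~\ref{thm:cont}(a)]
We may assume $\vphi\not\equiv0$. Fix $0<t<1$. For small $\delta$ consider on $\Omega_\delta$
\[
X=u_\delta+t\vphi-u,\qquad E_s=\{X>s\},\qquad a(s)=\mu(E_s)\quad(s\ge t).
\]
The sets $E_s$ are open. Since $X\le-\vphi$, they lie in the fixed compact set $\{\vphi\le-t\}$. As $u_\delta$ decreases to $u$, we have $a(t)\to0$ when $\delta\to0$. If $w$ is psh and $-1\le w\le0$, the comparison principle on $\{X+hw>s\}$ bounds $h^n\int_{E_{s+h}}(dd^cw)^n$ by $a(s)$. Thus
\begin{equation}\label{cap}
h^n\operatorname{cap}(E_{s+h},\Omega)\le a(s).
\end{equation}

For small $r$ let $\psi=\vphi_r$, so that $0\le\psi-\vphi\le\varpi(r)$. Put $X'=X+\frac t2(\psi-\vphi-\varpi(r))$. Then
\[
\{X\ge s+\varpi(r)\}\subset\{X'>s\}\subset E_s .
\]
The function $u+\frac12(X'-s)$ equals $\frac12(u+u_\delta)+\frac t4(\vphi+\psi)$ up to a constant. Comparing it with $u$ gives, for $0\le j<n$,
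\[
\int_{\{X\ge s+\varpi(r)\}}dd^cu\wed(dd^c\vphi)^j\wed(dd^c\psi)^{n-1-j}\le Ct^{1-n}a(s).
\]
Integrate $(X-s-\varpi(r))_+$ against $(dd^c\vphi)^n$ and use Lemma~\ref{lem:parts} as in \eqref{first}. Since $dd^c\psi\le Cr^{-2}\beta$, we obtain
\begin{equation}\label{step}
h\,a(s+\varpi(r)+h)\le Cr^{-2n}|E_s|+C_1t^{1-n}\varpi(r)\,a(s).
\end{equation}

Set $r_k=\exp(-c_02^k/4n)$ and $h_k=2^{-k}+2\cdot4^nC_1t^{1-n}\varpi(r_k)$. Define
\[
s_{k_0}=t,\qquad s_{k+1}=s_k+2^{-k}+\varpi(r_k)+h_k .
\]
The hypothesis says that $\sum\varpi(r_k)<\infty$. So all $s_k$ are at most $2t$ if $k_0$ is large, independently of $\delta$. Suppose that $a(s_k)\le4^{-nk}$. By \eqref{cap} and \eqref{volcap}, $|E_{s_k+2^{-k}}|\le C\exp(-c_02^k)$. Then \eqref{step} at the level $s_k+2^{-k}$ gives
\[
a(s_{k+1})\le C2^k\exp(-c_02^{k-1})+\tfrac12\,4^{-n(k+1)}\le4^{-n(k+1)},
\]
again provided $k_0$ is large. For small $\delta$ the induction starts at $k=k_0$, so $a(2t)=0$. By \eqref{cap} the open set $E_{3t}$ is empty. Thus $0\le u_\delta-u\le(3+\|\vphi\|_\infty)t$ on $\Omega_\delta$. Since $t$ is arbitrary, $u_\delta\to u$ locally uniformly.
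\end{proof}

The counterexample is based on the graph of a lacunary polynomial with $N$ terms. Along this curve the form $dd^c|z|^2$ has size about $1/N$ on each of $N$ annuli. This allows us to place over every annulus a thin well of depth about $1/N$, a different one for each annulus. The depths do not add up in the subsolution, but they do in the solution.

We write $z=(z_1,z_2,z'')$, ignoring $z''$ if $n=2$, and denote the Levi form by $\cL$. Let $q=16$. We shall fix, in this order, a large integer $l\geq5$, a small $\theta\in(0,\frac1{32}]$ and a large $N_0$. The constants $c,C,C_i,A$ below do not depend on $\theta$, $N_0$ or $N$. For $N\ge N_0$ put
\[
\eps=\frac\theta N,\qquad \zeta=2^{N+3}z_1-8,\qquad f(\zeta)=\sqrt\eps\sum_{k=1}^N\zeta^{q^k},\qquad w=w_N=z_2-f(\zeta).
\]
Then $(\zeta,w,z'')$ are global coordinates, and the cylinders $\{|\zeta|\le1\}$ are disjoint for different $N$. On $\bB$ both $|w|$ and $|\nabla w|$ are at most $S_N=\exp(q^{2N})$.

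For $1\le k\le N$ let $\kappa_k=q^{k-lN}$, and introduce the local coordinates
\[
\xi=q^k\log\zeta,\qquad \omega=\kappa_k\log w .
\]
The annuli $A_k=\{-2\le\operatorname{Re}\xi\le-1\}$ are disjoint. On $A_k$ the $k$-th term of $f$ dominates the derivative:
\begin{equation}\label{lac}
|\zeta f'(\zeta)|\ge\sqrt\eps\,q^k\Big(e^{-2}-\frac1{q-1}-\sum_{j\ge1}q^je^{-q^j}\Big)\ge\sqrt\eps\,q^{k-1}.
\end{equation}
Since $f'd\zeta=dz_2-dw$, it follows that
\begin{equation}\label{key}
\eps\,|d\xi|^2\le2q^2\big(|dz_2|^2+|dw|^2\big)\quad\text{for }\zeta\in A_k .
\end{equation}
Finally, let
\[
E_{N,k}=\big\{|z|<\tfrac12,\ \ \operatorname{Re}\xi\in(-\tfrac74,-\tfrac54),\ \ \operatorname{Re}\omega\in(-\tfrac74,-\tfrac54)\big\}.
\]

\begin{lem}\label{lem:sub}
There is $\vphi\in PSH(\bB)\cap C^0(\bar\bB)$, vanishing on $\partial\bB$, with $\vphi\ge A(|z|^2-1)$ and $\varpi(r)=O(1/\log\log\frac1r)$, such that
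\begin{equation}\label{levi}
\cL\vphi\ge c\,\eps\big(|d\xi|^2+|d\omega|^2\big)+|dz''|^2\quad\text{on each }E_{N,k}.
\end{equation}
\end{lem}

\begin{proof}
Fix a smooth function $0\le\vartheta\le1$, supported in $(-2,-1)$ and equal to $1$ on $[-\frac74,-\frac54]$. Put $\vartheta_k=\vartheta(\operatorname{Re}\xi)$ and $g_k=|w|^{2\kappa_k}-1$, and define
\[
\eta_N=\eps\sum_{k=1}^N\vartheta_k^2g_k,\qquad P_N=q^{-N}|w|^{2q^{-2N}},
\]
\[
\vphi_0=C_2|z|^2+\sum_{N\ge N_0}(P_N+\eta_N).
\]
On $\bB$ we have $|g_k|\le e^2$ and $0\le P_N\le e^2q^{-N}$. The terms $\eps\vartheta_k^2g_k$, taken over all $N$ and $k$, have disjoint supports, and $\eps\to0$ as $N\to\infty$. So the series converges uniformly, and $|\vphi_0|\le C$.

Each $P_N$ is psh. We show that $\cL(P_N+\eta_N)\ge-C|dz|^2$ at the points of $\bB$ where $\zeta\in A_k$ and $w\ne0$.

Suppose first that $|w|\le q^{-6N}$. We have $|\partial g_k|^2=|w|^{2\kappa_k}\cL g_k\le\cL g_k$. The Cauchy--Schwarz inequality therefore absorbs the mixed term in $\cL(\vartheta_k^2g_k)$, and \eqref{key} gives
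\[
\cL\eta_N\ge-C\eps|d\xi|^2\ge-C_1\big(|dz_2|^2+|dw|^2\big).
\]
On the other hand,
\[
\cL P_N\ge q^{-5N}|w|^{-1}|dw|^2\ge q^N|dw|^2\ge C_1|dw|^2 .
\]

Suppose next that $|w|\ge q^{-6N}$. Here $|w|\le1+\sqrt N$. The function $g_k$ and its derivatives in $z$ of order at most two are bounded by $\kappa_kq^{C_3N}$, and those of $\vartheta_k^2$ by $q^{C_3N}$, where $C_3$ is an absolute constant. We fix $l$ so large that this gives $\cL\eta_N\ge-|dz|^2$.

The hypersurfaces $\{w_N=0\}$ are removable for continuous psh functions. Since the $\eta_N$ have disjoint supports, the partial sums of $\vphi_0$ are psh for $C_2=C_1+1$. Hence $\vphi_0$ is psh. On $E_{N,k}$ we have $\vartheta_k=1$ and $|w|\le q^{-6N}$, so
\[
\cL\vphi_0\ge|dz|^2+|dw|^2+\eps e^{-4}|d\omega|^2 .
\]
By \eqref{key} this implies \eqref{levi} for $\vphi_0$.

Now let $z,z'\in\bB$ with $|z-z'|\le r<1$. For $0<a\le2q^{-2N}$,
\[
\big||w(z)|^a-|w(z')|^a\big|\le(S_Nr)^a\le e^2r^a .
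\]
The values of $\vartheta_k^2$ differ by at most $\min\{1,Cq^{2N}r\}\le Cr^{q^{-lN}}$. At most two of the terms $\eps\vartheta_k^2g_k$ are nonzero at $z$ or $z'$, and $\sum Nq^{-N}<\infty$. Consequently
\[
|\vphi_0(z)-\vphi_0(z')|\le Cr+C\sup_{N}N^{-1}r^{q^{-lN}} .
\]
If $q^{lN}\ge\sqrt{\log(1/r)}$, then $N\ge c\log\log\frac1r$. Otherwise $r^{q^{-lN}}\le\exp(-\sqrt{\log(1/r)})$. So the right side is $O(1/\log\log\frac1r)$.

Finally take a constant $C_4\ge1+\sup|\vphi_0|$, put $A=4C_4$, and let
\[
\vphi=\max\{\vphi_0-C_4,\ A(|z|^2-1)\}.
\]
This function equals $\vphi_0-C_4$ for $|z|\le\frac12$ and $A(|z|^2-1)$ near $\partial\bB$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}(b)]
On $E_{N,k}$ let $\mu$ be the $n$-th exterior power of the K\"ahler form corresponding to the right side of \eqref{levi}. Let $\mu=0$ outside these disjoint open sets. Then $\mu$ is absolutely continuous, has compact support, and belongs to $\cM(\vphi,\bB)$. Let $u$ solve \eqref{DP}, so that $A(|z|^2-1)\le u\le0$. We compare the values of $u$ at $0$ and at $p_N=(2^{-N},0,\dots,0)$.

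\emph{The value at $0$.} At the origin $\zeta=-8$, so $|w_N(0)|\ge1$ if $N_0$ is large. Hence
\[
H=\sum_{N\ge N_0}q^{-3N}\log\frac{|w_N|}{S_N}
\]
is a nonpositive psh function in $\bB$ with $H(0)\ge-2q^{-N_0}$. On $E_{N,k}$,
\[
H\le-q^{-3N}/\kappa_k\le-q^{(l-4)N}\le-A\le u .
\]
Thus $\max\{H,-A\}\le u$ holds $\mu$-almost everywhere. By the domination principle it holds everywhere, and
\begin{equation}\label{origin}
u(0)\ge-2q^{-N_0}.
\end{equation}

\emph{The value at $p_N$.} Extend $u$ by $A(|z|^2-1)$ outside $\bB$. The resulting function $U$ is psh in $\bC^n$. Fix a smooth radial probability density $\varrho$ supported in $\{|z''|\le\frac18\}$. Let $m(x,y)$ be the mean of $U$ over $|\zeta|=e^x$ and $|w|=e^y$, with $z''$ distributed according to $\varrho$. The function $m$ is convex and nondecreasing in each variable. Since $p_N$ is the origin of the coordinates $(\zeta,w,z'')$, we have $m\ge u(p_N)$. Put
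\[
m_k(x,y)=m(x/q^k,\,y/\kappa_k),\qquad x,y\in[-2,-1].
\]
At all points that enter these means, $|z_1|,|w|,|z''|\le\frac18$ and $|\zeta|<1$. On each circle $|\zeta|=\mathrm{const}<1$, the mean of $|f|^2$ is at most $N\eps=\theta$. The mean of $|f|^4$ is at most $2\theta^2$, because the numbers $q^i+q^j$, $i\le j$, are distinct. This has three consequences.
\begin{enumerate}
\item[(i)] We have $|f|\le\frac14$, and hence $|z|<\frac12$, on at least half of each circle.
\item[(ii)] The means of $|U|\le A(1+|z|^2)$ are uniformly bounded.
\item[(iii)] Since $U\le A(|z|^2-1)_+\le C|f|^4$, we have $m_k\le C\theta^2$.
\end{enumerate}

A bounded psh function with $(dd^cU)^n\ge F\beta^n$, where $F\geq0$ is constant, satisfies $dd^cU\wed\beta^{n-1}\ge F^{1/n}\beta^n$; see \cite{Di09}. Apply this on $E_{N,k}$ in the coordinates $(\xi,\omega,z''/\sqrt{\tau\eps})$, where $\tau>0$. Using also the positivity of $dd^cU$ elsewhere, we obtain the inequality of measures
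\[
U_{\xi\bar\xi}+U_{\omega\bar\omega}+\tau\eps\sum_{i\ge3}U_{z_i\bar z_i}\ \ge\ c\,\tau^{(n-2)/n}\eps\,\mathbf 1_{E_{N,k}} .
\]
Average it over the arguments of $\zeta$ and $w$, and against $\varrho$. In the sum over $i$ move the derivatives onto $\varrho$. By (i) and (ii),
\[
\Delta m_k\ge\big(c\,\tau^{(n-2)/n}-C\tau\big)\eps\quad\text{on }(-\tfrac74,-\tfrac54)^2
\]
in the sense of distributions. For a fixed small $\tau$ this says that $\Delta m_k\ge c\eps$. The mean of $m_k$ on the circle of radius $\frac14$ about $(-\frac32,-\frac32)$ then exceeds its value at the centre by at least $c\eps/64$. By monotonicity, with a new constant $c$,
\[
m_k(-1,-1)\ge m_k(-2,-2)+c\eps,\qquad m_{k+1}(-2,-2)\ge m_k(-1,-1).
\]
Summing over $k$ and using (iii), we get
\[
u(p_N)\le m_1(-2,-2)\le m_N(-1,-1)-cN\eps\le C\theta^2-c\theta .
\]

Fix $\theta$ so small that the right side is at most $-c\theta/2$. Then fix $N_0$ so large that, in addition to the earlier requirements, $2q^{-N_0}\le c\theta/4$. By \eqref{origin},
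\[
u(p_N)\le u(0)-c\theta/4\qquad\text{for all }N\ge N_0 .
\]
Since $p_N\to0$, the solution $u$ is discontinuous at the origin.
\end{proof}

\end{document}
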